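\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{enumerate}

\newtheorem{theo}{Theorem}
\renewcommand{\thetheo}{\Alph{theo}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rems}[thm]{Remarks}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Y}{Y}
\DeclareMathOperator{\MinVol}{MinVol}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Minimal volume and integral pinching of the curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

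\begin{abstract}
We prove that a closed non-flat Riemannian manifold $(M^n,g)$, $n\geq 3$, carries a second metric whose sectional curvature lies between $-1$ and $1$ and whose volume is at most $C(n)\int_M|\Rm_g|^{n/2}dv_g$. If the Yamabe invariant $\Y$ of $g$ is positive, the unit balls of this metric have volume at least $c(n)\Y^{n/2}$. Hence Gromov's minimal volume is comparable to the infimum of the scale invariant curvature integral, and a manifold on which this integral is small has an $F$-structure of positive rank. We also obtain finiteness theorems under an integral pinching with an arbitrary constant, and a conformally invariant finiteness theorem in dimension four.
\end{abstract}
\maketitle

\section{Introduction}

A pointwise bound on the curvature restricts the topology in two ways. Below an optimal threshold, it forces Betti numbers to vanish or the manifold to be a space form. Above the threshold, the theorems of J.~Cheeger and M.~Gromov take over: there are finitely many possibilities unless the manifold collapses, and a collapsed manifold has local torus symmetries (\cite{Che,Gro81,CG}).

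Results of the first kind survive when the bound is only required for the scale invariant $L^{n/2}$ norm, provided that this norm is compared with the Yamabe invariant
\[
\Y(M,[g])=\inf_{u\neq 0}\frac{\int_M\left(\frac{4(n-1)}{n-2}|du|^2+R_gu^2\right)dv_g}{\left(\int_M|u|^{\frac{2n}{n-2}}dv_g\right)^{\frac{n-2}{n}}}.
\]
This was shown in dimension four by M.~Gursky \cite{Gur} and by A.~Chang, M.~Gursky and P.~Yang \cite{CGY}. In higher dimensions, V.~Bour and G.~Carron proved the following statement, in which $-\rho_g$ is the smallest eigenvalue of the traceless part of the curvature operator.

\begin{thm}[\cite{BC}]\label{thm:BC}
Let $(M^n,g)$, $n\geq 4$, be a closed manifold with
\begin{equation}\label{eq:BC}
\|\rho_g\|_{L^{n/2}}<\frac1{n(n-1)}\Y(M,[g]).
\end{equation}
Then $b_k(M)=0$ for $1\leq k\leq\frac{n-3}2$ and for $k=\frac n2$.
\end{thm}

The proof uses harmonic forms, so it only sees real cohomology, and it needs a positive Yamabe invariant. This article deals with results of the second kind. We ask what an arbitrary bound on
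\[
\cE(g)=\int_M|\Rm_g|^{\frac n2}dv_g
\]
says about the smooth manifold $M$, and what part the Yamabe invariant plays. The answer is that an integral bound can always be traded for a pointwise one, and that the Yamabe invariant then bounds the amount of collapsing.

\begin{theo}\label{thm:main}
For each $n\geq3$ there is a constant $C(n)$ with the following property. If $(M^n,g)$ is a closed connected Riemannian manifold which is not flat, then $M$ has a metric $h$ such that
\begin{enumerate}[i)]
\item $|\sec_h|\leq 1$;
\item $\displaystyle \vol(M,h)\leq C(n)\int_M|\Rm_g|^{\frac n2}dv_g$;
\item if $\Y(M,[g])>0$, every unit ball of $h$ has volume at least $C(n)^{-1}\Y(M,[g])^{\frac n2}$.
\end{enumerate}
\end{theo}

Nothing is assumed on the Ricci curvature, the volume, the diameter or the Sobolev constant of $g$. Recall that the minimal volume $\MinVol(M)$ is the infimum of the volumes of the metrics with $|\sec|\leq1$ (\cite{Gro82}). The first two assertions give:

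\begin{theo}\label{thm:minvol}
Every closed manifold of dimension $n\geq 3$ satisfies
\[
C(n)^{-1}\inf_g\cE(g)\leq\MinVol(M)\leq C(n)\inf_g\cE(g).
\]
Moreover, there is $\ve(n)>0$ such that if $M$ has a metric with $\cE(g)<\ve(n)$, then
\begin{itemize}
\item $M$ carries an $F$-structure of positive rank;
\item if $n=4$, then $\MinVol(M)=\inf_g\cE(g)=0$.
\end{itemize}
\end{theo}

With the third assertion, we can treat pinching conditions of the type \eqref{eq:BC} with any constant.

\begin{theo}\label{thm:finite}
Let $n\geq 3$ and $\Lambda>0$. Consider the closed connected $n$-manifolds which have a metric with
\begin{equation}\label{eq:pinch}
\Y(M,[g])>0\quad\text{and}\quad\|\Rm_g\|_{L^{n/2}}\leq\Lambda\Y(M,[g]).
\end{equation}
\begin{enumerate}[i)]
\item Each of them has a metric with $|\sec|\leq1$ and diameter at most $C(n)\Lambda^{n/2}$. Its Betti numbers over any field are bounded in terms of $n$ and $\Lambda$.
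\item Those which are simply connected and have finite $\pi_2$ fall into finitely many diffeomorphism types.
\item For each $Y_0>0$, those for which the metric also satisfies $\Y(M,[g])\geq Y_0$ fall into finitely many diffeomorphism types. Each is homotopy equivalent to a simplicial complex with at most $C(n,Y_0)\,\cE(g)$ simplices.
\end{enumerate}
\end{theo}

In dimension four the hypotheses can be made conformally invariant. We norm the Weyl tensor as an operator on $2$-forms.

\begin{theo}\label{thm:four}
Given $Y_0>0$ and $\Lambda>0$, only finitely many diffeomorphism types of closed connected four-manifolds have a conformal class with
\[
\Y(M,[g])\geq Y_0,\qquad\int_M|W_g|^2dv_g\leq\Lambda,\qquad\chi(M)\geq-\Lambda.
\]
\end{theo}

\begin{cor}\label{cor:four}
For each $\delta>0$, only finitely many diffeomorphism types of closed connected four-manifolds with $\chi(M)>0$ have a conformal class with
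\[
\Y(M,[g])>0\quad\text{and}\quad\int_M|W_g|^2dv_g\leq(1-\delta)\,8\pi^2\chi(M).
\]
\end{cor}

For $\delta>\frac12$, the only such manifolds are $\bS^4$ and $\R\mathbb P^4$, by \cite{CGY}. A.~Chang, J.~Qing and P.~Yang \cite{CQY} obtained finiteness under the additional assumption that $g$ is Bach-flat. The corollary also answers a question of M.~Lai \cite{Lai}: the values taken by his normalized Weyl energy of smooth four-manifolds can only accumulate at $1$.

\begin{rems}
i) The exponent cannot be lowered. If $q<\frac n2$, gluing a tiny copy of $M$ to a round sphere gives a metric of volume one on $M$ with $\|\Rm\|_{L^q}\leq C(n)$. Lens spaces show that $Y_0$ is needed in Theorem~\ref{thm:finite}~iii).

ii) If $g$ is a Yamabe minimizer, then $\|\Rm_g\|_{L^{n/2}}\leq C(n)(\|\rho_g\|_{L^{n/2}}+|\Y(M,[g])|)$. So for $n\geq7$, Theorems~\ref{thm:BC} and~\ref{thm:finite}~ii) show that only finitely many simply connected $n$-manifolds have a Yamabe minimizer satisfying \eqref{eq:BC}. We do not prove that they are spheres, and our constants are not explicit.

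iii) For an Einstein four-manifold, $\cE(g)$ is a fixed multiple of $\chi(M)$. Its minimal volume is therefore comparable to its Euler characteristic.
\end{rems}

The earlier results that we know use some further control of the metric. The finiteness theorem of M.~Anderson and J.~Cheeger \cite{AC} bounds $\cE(g)$, but also the Ricci curvature pointwise, the volume and the diameter. The convergence theorems of D.~Yang \cite{Yang} and K.~Akutagawa \cite{Aku} use a norm of the curvature with an exponent larger than $\frac n2$. The Ricci flow arguments of \cite{CWY,CCL} need $\cE$ to be small, globally or locally, compared with a Sobolev constant or an entropy. J.~Cheeger and G.~Tian \cite{CT} handled collapsing under a bound on $\cE$ for Einstein four-manifolds. The simplicial volume, which bounds the minimal volume from below, is estimated by curvature integrals in \cite{Gal} for exponents larger than $\frac n2$, and by an integral of the scalar curvature in the recent preprint \cite{OAI}. It vanishes on simply connected manifolds, and so it gives no upper bound for $\MinVol$.

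The proof of Theorem~\ref{thm:main} has two parts. The first rests on the observation that
\[
\int|\Rm|^{\frac n2}\left(1-\lambda t|\Rm|\right)dv
\]
decreases along the Ricci flow as long as $t|\Rm|$ is small, without any Sobolev inequality. We stop the flow at each point when $t|\Rm|$ reaches a small threshold, and the monotonicity bounds the size of the set of stopping points. To carry this out we use D.~Yang's local Ricci flow \cite{Yang} and the idea, due to R.~Hochard \cite{Hoc} and M.~Simon and P.~Topping \cite{ST}, of a flow on shrinking domains. In the second part, an equation of Loewner--Nirenberg type \cite{LN} provides a conformal metric of bounded curvature. A sharp gradient estimate, analogous to T.~Colding's estimate for the Green function \cite{Col}, shows that its volume is controlled outside cylindrical necks. These necks play the same role as in \cite{AC}, and we shorten them.

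Section~\ref{sec:bounded} collects facts about metrics of bounded curvature. The monotonicity formula is proved in Section~\ref{sec:flow} and used in Section~\ref{sec:reg} to regularize the metric. Section~\ref{sec:conf} is about the conformal change. Section~\ref{sec:necks} treats the necks and ends the proof of Theorem~\ref{thm:main}, and the other theorems are deduced in Section~\ref{sec:appl}.

\section{Metrics of bounded curvature}\label{sec:bounded}

We fix $n\geq3$ and put $p=\frac n2$. The Laplacian is $\Delta=\operatorname{tr}\nabla^2$, and $N_R(A)$ is the $R$-neighborhood of a set $A$. The letters $c$ and $C$ denote positive constants depending only on $n$, and $C_k$ also depends on $k$. Any other dependence is displayed.

We call a metric \emph{regular} if $|\nabla^k\Rm|\leq C_k$ for all $k\geq0$. No bound on the injectivity radius is assumed. Suppose that the metric is regular on a relatively compact ball $B(x,1)$. Its pull-back by $\exp_x$ to a ball of radius $c$ is then uniformly equivalent to the Euclidean metric, with bounded derivatives of all orders. Interior elliptic and parabolic estimates will always be applied in these \emph{lifted charts}. They also give the following two facts.

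\begin{itemize}
\item \emph{Interpolation.} If a tensor $T$ satisfies $|\nabla^kT|\leq C_k$ for all $k$ and $|T|\leq\delta$ on $B(x,1)$, then $|\nabla^kT|(x)\leq C_k\sqrt\delta$ for all $k$.
\item \emph{Mollification.} If $f$ is $1$-Lipschitz, averaging $f\circ\exp_x$ against a fixed radial kernel of small support gives a smooth function $f_*$ with $|f_*-f|\leq1$ and $|\nabla^kf_*|\leq C_k$ for $k\geq1$. It is defined at the points $x$ as above.
\end{itemize}

\begin{lem}\label{lem:cover}
Let $M$ be closed with $|\Rm|\leq C$, let $\mu$ be a finite measure on $M$, and let $A\subset M$. If $\vol B(x,1)\leq K\mu(B(x,R))$ for every $x\in A$, then for every $R'>0$,
\[
\vol N_{R'}(A)\leq C(R,R')\,K\,\mu(N_R(A)).
\]
\end{lem}
\begin{proof}
Take a maximal $2R$-separated subset $\{x_i\}$ of $A$. The balls $B(x_i,R)$ are disjoint and the balls $B(x_i,2R+R')$ cover $N_{R'}(A)$. By the Bishop--Gromov inequality, the volume of the latter is at most $C(R,R')\vol B(x_i,1)$.
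\end{proof}

We also need a description of almost round metrics which is uniform in the fundamental group.

\begin{lem}\label{lem:round}
Let $(\Sigma^{n-1},\gamma)$ be closed, connected and regular, with $|\sec-1|\leq\delta$. If $\delta$ is small enough, in terms of $n$ and the regularity constants, then:
\begin{enumerate}[i)]
\item $\vol(\Sigma,\gamma)=(1+O(\delta))\vol(\bS^{n-1})/|\pi_1(\Sigma)|$;
\item there is a metric $\bar\gamma$ of constant curvature $1$ with $\|\bar\gamma-\gamma\|_{C^2(\gamma)}\leq\frac12$;
\item for a smooth family $(\gamma_s)_{s\in[s_0,s_1]}$ of such metrics, there is a smooth isotopy $\phi_s$ with $\phi_{s_0}=\mathrm{id}$ and $\bar\gamma_s=\phi_s^*\bar\gamma_{s_0}$.
\end{enumerate}
\end{lem}
\begin{proof}
By Klingenberg's estimate, the universal cover $\tilde\Sigma$ has injectivity radius at least $\pi/\sqrt{1+\delta}$. The volume comparison theorems give i). By the Cheeger--Gromov compactness theorem, $\tilde\Sigma$ converges smoothly to the unit sphere, up to diffeomorphisms, when $\delta\to0$.

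For small $\delta$, the first $n$ nonzero eigenvalues of $\tilde\Sigma$ are thus separated from the others. Let $E$ be the sum of their eigenspaces, with the $L^2$ product. Let $e\colon\tilde\Sigma\to E^*$ be the evaluation map, and $\Psi=e/|e|$. On the round sphere, $\Psi$ is an isometry onto the unit sphere of $E^*$. Hence for small $\delta$ it is a diffeomorphism, and the pull-back $\bar\gamma$ of the round metric is $C^2$ close to $\gamma$. The group $\Gamma=\pi_1(\Sigma)$ acts orthogonally on $E^*$ and $\Psi$ is equivariant, so $\bar\gamma$ descends to $\Sigma$.

For a family, the spaces $E_s^*$ form a smooth Euclidean vector bundle over $[s_0,s_1]$ with an orthogonal action of $\Gamma$. Parallel transport for a $\Gamma$-invariant metric connection gives equivariant isometries $I_s\colon E_s^*\to E_{s_0}^*$. The maps $\Psi_{s_0}^{-1}\circ I_s\circ\Psi_s$ descend to the required isotopy.
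\end{proof}

\section{The Ricci flow with variable speed}\label{sec:flow}

Let $U$ be an open subset of a closed manifold $M$, and let $g_*$ be a smooth metric defined near $\overline U$. Let $d$ be the distance to $\partial U$, with $d=\infty$ if $U=M$. We assume that on $U$
\begin{equation}\label{eq:hyp}
|\Rm|\leq\ve\quad\text{and}\quad|\nabla^k\Rm|\leq A_k\ \text{ for all }k,
\end{equation}
where the $A_k=A_k(n)$ will be specified in Section~\ref{sec:reg}. Let $L\geq10$. By mollifying $d$, we find a smooth function $\chi\colon U\to[0,1]$ with
\begin{equation}\label{eq:chi}
\chi=0\text{ on }\{d\leq L\},\quad\chi=1\text{ on }\{d\geq2L\},\quad|\nabla^k\chi|\leq C_k/L\ \text{ for }k\geq1.
\end{equation}
Put $\Omega=\{\chi>0\}$. In this section, the constants do not depend on $\ve$ or $L$.

\subsection{Existence}

\begin{lem}\label{lem:exist}
If $\ve$ is small enough, there are smooth families of metrics $g(t)$ and of functions $\chi_t$ on $\Omega$, for $t\in[1,4]$, such that $g(1)=g_*$ and
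\begin{equation}\label{eq:flow}
\partial_tg=-2\chi_t^2\Ric,\qquad|\Rm|\leq C\sqrt\ve.
\end{equation}
Moreover $0<\chi_t\leq\min(1,2\chi)$, $\chi_t=1$ on $\{d>2L+1\}$, and
\begin{equation}\label{eq:chit}
|\nabla\chi_t|^2+\chi_t|\nabla^2\chi_t|\leq C/L.
\end{equation}
\end{lem}
\begin{proof}
The metric $g_\chi=\chi^{-2}g_*$ is complete and regular on $\Omega$, and the $g_\chi$-derivatives of $\log\chi$ of all positive orders are bounded. We first solve the DeTurck version
\[
\partial_tG=-2\chi^2\Ric(G)+\mathcal L_XG,\qquad X^l=\chi^2G^{ij}\left(\Gamma(G)-\Gamma(g_*)\right)^l_{ij},\qquad G(1)=g_*.
\]
Write $G=g_*+\chi^4z$, so that $|G-g_*|_{g_*}=\chi^2|z|_{g_\chi}$. Near a point $x$, multiplying both metrics by $\chi(x)^{-2}$ preserves the form of the equation and replaces $\chi$ by $\chi/\chi(x)$. In a lifted chart of $g_\chi$, all the data are then bounded with their derivatives. The equation therefore reads
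\[
\partial_tz=\Delta_{g_\chi}z+\mathcal Bz+\mathcal Q(z)-2\chi^{-2}\Ric(g_*),\qquad z(1)=0.
\]
Here $\mathcal B$ is a linear operator of order one, and $\mathcal Q$ is a smooth function of $(z,\nabla z,\nabla^2z)$ for small $z$, vanishing to second order at zero. The coefficients of both are bounded for $g_\chi$, with all their derivatives. By interpolation and \eqref{eq:hyp}, the last term has $C^k(g_\chi)$ norm at most $C_k\sqrt\ve$.

On $\Omega\times[1,4]$, the linear problem $(\partial_t-\Delta_{g_\chi}-\mathcal B)z=f$, $z(1)=0$, has a unique bounded solution, and $\|z\|_{C^{2,\alpha}}\leq C\|f\|_{C^\alpha}$ in parabolic H\"older norms. Indeed the maximum principle bounds $\sup|z|$, and the Schauder estimates apply in lifted charts. For small $\ve$, the contraction principle gives a solution of the nonlinear problem with $\|z\|_{C^{2,\alpha}}\leq C\sqrt\ve$. It is smooth by parabolic regularity. Measured with $g_*$, it satisfies
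\[
|G-g_*|\leq C\sqrt\ve\chi^2,\quad|\Gamma(G)-\Gamma(g_*)|\leq C\sqrt\ve\chi,\quad|\Rm(G)|\leq C\sqrt\ve,\quad|X|\leq C\sqrt\ve\chi^3.
\]
So $-X$ generates diffeomorphisms $\phi_t$ of $\Omega$, with $\phi_1=\mathrm{id}$. They move points by less than $1$ and change $\chi$ by a factor at most $2$. We take $g(t)=\phi_t^*G(t)$ and $\chi_t=\chi\circ\phi_t$. Then \eqref{eq:chit} follows from the same estimate for $\chi$ and $G(t)$, which is a consequence of \eqref{eq:chi}.
\end{proof}

If $\Ric(g_*)=0$ on $U$, this flow is stationary. It is important that the cut-off creates no curvature of its own.

\subsection{The monotonicity formula}

\begin{lem}\label{lem:mono}
There are constants $\lambda$ and $L$, depending only on $n$, such that the following holds for $\ve$ small enough. Let $\vp_t=|\Rm|^p(1-\lambda t|\Rm|)$. Then $\vp_t\geq\frac12|\Rm|^p$, and the flow of Lemma~\ref{lem:exist} satisfies
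\begin{equation}\label{eq:mono}
\int_{\{d>4L\}}\vp_4\,dv_{g(4)}+\frac12\int_1^4\!\!\int_\Omega|\Rm|^{p+1}dv\,dt\leq\int_U\vp_1\,dv_{g_*}.
\end{equation}
For a Ricci flow on $M\times[0,t_0]$ with $t|\Rm|\leq\ve$, we have in the same way
\begin{equation}\label{eq:mono0}
\int_M\vp_{t_0}\,dv_{g(t_0)}+\int_0^{t_0}\!\!\int_M|\Rm|^{p+1}dv\,dt\leq\cE(g(0)).
\end{equation}
\end{lem}
\begin{proof}
Put $\sigma=\chi_t^2\leq1$. Under \eqref{eq:flow},
\[
\partial_t\Rm=\sigma(\Delta\Rm+\Rm*\Rm)+\nabla\sigma*\nabla\Rm+\nabla^2\sigma*\Rm.
\]
For a small $\delta>0$, let $a=(|\Rm|^2+\delta^2)^{1/2}$. Then $|\nabla a|\leq|\nabla\Rm|$ and
\[
\partial_ta\leq\sigma\Delta a-\sigma\frac{|\nabla\Rm|^2-|\nabla a|^2}a+Ca^2+C|\nabla\sigma||\nabla\Rm|+C|\nabla^2\sigma|a.
\]
Let $f(a)=a^p-\lambda ta^{p+1}$. Since $p\geq\frac32$, when $\lambda ta\leq c$ we have
\begin{equation}\label{eq:convex}
\tfrac12a^p\leq f\leq a^p,\qquad a^{p-1}\leq f'\leq pa^{p-1},\qquad f''\geq\tfrac12a^{p-2}.
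\end{equation}
It follows that
\[
f''|\nabla a|^2+\frac{f'}a\left(|\nabla\Rm|^2-|\nabla a|^2\right)\geq\tfrac12a^{p-2}|\nabla\Rm|^2.
\]
The explicit dependence of $f$ on $t$ contributes $-\lambda a^{p+1}$ to its time derivative, and $\partial_tdv=-\sigma R\,dv$. We write $\sigma\Delta f=\dv(\sigma\nabla f)-\langle\nabla\sigma,\nabla f\rangle$ and apply Young's inequality to the terms containing $\nabla\sigma$. This gives
\begin{multline*}
\partial_t(f\,dv)\leq\Big[\dv(\sigma\nabla f)-\tfrac14\sigma a^{p-2}|\nabla\Rm|^2+(C_0-\lambda)a^{p+1}\\
+C\Big(\frac{|\nabla\sigma|^2}\sigma+|\nabla^2\sigma|\Big)a^p\Big]dv,
\end{multline*}
where $C_0$ does not depend on $\lambda$. We choose $\lambda=C_0+1$, and then $\ve$ so small that \eqref{eq:convex} holds for small $\delta$. If $\sigma\equiv1$, integrating over $M$ and letting $\delta\to0$ proves \eqref{eq:mono0}.

In general, let $\zeta\colon U\to[0,1]$ be $\frac1L$-Lipschitz for $g_*$, equal to $1$ on $\{d\leq3L\}$ and to $0$ on $\{d\geq4L\}$. By \eqref{eq:chit}, the last term above is at most $\frac CL\zeta^2a^p$. We use the weight
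\[
\Theta=1-\frac{t-1}6\zeta^2\in[\tfrac12,1],\qquad\partial_t\Theta=-\frac{\zeta^2}6,\qquad|\nabla\Theta|\leq\frac CL\zeta.
\]
For $\iota>0$, let $\theta$ be a Lipschitz function of $\chi$ which vanishes for $\chi\leq\iota$, equals $1$ for $\chi\geq2\iota$, and satisfies $|\nabla\theta|\leq C/\iota$. Then $\sigma|\nabla\theta|^2$ is bounded by $C$ and supported in $\{\iota\leq\chi\leq2\iota\}$.

We multiply the inequality by $\Theta\theta^2$ and integrate by parts. As $|\nabla f|\leq pa^{p-1}|\nabla\Rm|$, the cross terms are absorbed by the gradient term, and we get
\[
\frac d{dt}\int\Theta\theta^2f\,dv\leq-\frac12\int\theta^2a^{p+1}dv+\Big(\frac CL-\frac1{12}\Big)\int\theta^2\zeta^2a^pdv+C\vol_{g_*}\{\iota\leq\chi\leq2\iota\}.
\]
Choose $L\geq12C$ and integrate over $[1,4]$. Since $\Omega$ has finite volume, we can let $\iota\to0$ and $\delta\to0$. This gives \eqref{eq:mono}.
\end{proof}

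All the terms of \eqref{eq:mono} and \eqref{eq:mono0} are invariant under parabolic rescaling.

\section{The regularized metric}\label{sec:reg}

From now on, $(M^n,g)$ is closed, connected and not flat. We write $\cE=\cE(g)>0$ and $\Y_+=\max(\Y(M,[g]),0)$.

\begin{prop}\label{prop:reg}
There are a metric $\bar g$ on $M$, a smooth positive function $r$ and a nonempty compact set $S\subset M$ with the following properties, in which $\hat g=r^{-2}\bar g$.
\begin{enumerate}[i)]
\item For $\bar g$, we have $|\nabla^k\Rm|\leq C_kr^{-2-k}$ and $|\nabla^kr|\leq C_kr^{1-k}$ for all $k$. In particular $\hat g$ is regular.
\item For each $x\in M$ there is $y\in S$ with $d_{\bar g}(x,y)+r(y)\leq Cr(x)$.
\item For all $\tau,R>0$, the $R$-neighborhood for $\hat g$ of $S\cup\{r^2|\Rm_{\bar g}|\geq\tau\}$ has $\hat g$-volume at most $C(\tau,R)\,\cE$.
\item Every unit ball of $\hat g$ has volume at least $c\Y_+^p$.
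\end{enumerate}
\end{prop}

\subsection{The flow on shrinking domains}

We use Shi's local estimates \cite{Shi} in the following form. There are constants $A_k(n)$ such that, if a Ricci flow on $V\times[t_*/16,t_*]$ satisfies $t|\Rm|\leq1$, then
\[
|\nabla^k\Rm|(x,t)\leq A_kt_*^{-1-k/2}\quad\text{for }t\in[t_*/4,t_*]
\]
whenever $B_{g(t_*/4)}(x,\sqrt{t_*})$ is relatively compact in $V$. These are the constants of \eqref{eq:hyp}. We then fix $\lambda$, $L$ and a small $\ve$, all depending only on $n$. Finally we put $v_0=c_0\Y_+^p$, where the small constant $c_0(n)$ will be chosen after Lemma~\ref{lem:yamabe}. Since $\Y_+\leq\Y(\bS^n)$, we may assume that $v_0$ is less than the volume of the Euclidean unit ball.

Let $t_j=4^jt_0$ and $\ell_j=\sqrt{t_j}$. We take $t_0$ so small that the Ricci flow starting at $g$ exists on $[0,t_1]$ with $t|\Rm|<\ve$, and that all the balls of radius $\ell_0$ for $g(t_0)$ have volume larger than $v_0\ell_0^n$. As $n\geq3$, we can choose $J\geq1$ with
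\begin{equation}\label{eq:J}
4^J\ell_J^{-n}\vol(M,g(t_0))\leq\cE.
\end{equation}

We construct open sets $M=U_0\supset U_1\supset\dots\supset U_J$, possibly empty, and we extend the Ricci flow to a neighborhood of $\overline{U_j}$ for $t\in[0,t_j]$, in such a way that
\begin{equation}\label{eq:ind}
t|\Rm|\leq\ve\ \text{ on }U_j\times[0,t_j],\qquad|\nabla^k\Rm|\leq A_k\ell_j^{-2-k}\ \text{ on }U_j\times\{t_j\}.
\end{equation}
This holds for $j=0$. Suppose that it holds for some $j$, and let $g_j=g(t_j)$. The metric $g_*=\ell_j^{-2}g_j$ satisfies \eqref{eq:hyp} on $U_j$. We denote by $d_j$ and $\chi_j$ the corresponding functions $d$ and $\chi$, and we put $B_j(x)=B_{g_j}(x,\ell_j)$.

If $j<J$, Lemma~\ref{lem:exist} extends the Ricci flow to $\{d_j>3L\}\times[0,t_{j+1}]$, with $t|\Rm|\leq1$. By Shi's estimates,
\begin{equation}\label{eq:shi}
|\nabla^k\Rm|\leq A_k\ell_{j+1}^{-2-k}\quad\text{on }\{d_j>4L\}\times[t_j,t_{j+1}].
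\end{equation}
Let $S_j$ be the compact set of the points $x$ with $d_j(x)\geq5L$ such that
\begin{itemize}
\item[(a)] either $t|\Rm|(x,t)\geq\ve$ for some $t\in[t_j,t_{j+1}]$,
\item[(b)] or $\vol_{g_j}B_j(x)\leq v_0\ell_j^n$.
\end{itemize}
Then $U_{j+1}=\{d_j>5L\}\setminus S_j$ satisfies \eqref{eq:ind}. At the last step, we put $S_J=\{d_J\geq5L\}$ and $U_j=\emptyset$ for $j>J$.

By the choice of $t_0$, we have $S_0=\emptyset$ and $U_1=M$. So $M$ is the disjoint union of the sets $Z_j=U_j\setminus U_{j+1}$, $1\leq j\leq J$. We put $S=\bigcup_jS_j$.

\subsection{The energy measure}

Let $\mathcal D$ be the union of $M\times[0,t_0]$ and of the sets $\{d_j>4L\}\times[t_j,t_{j+1}]$ for $j<J$. Define a measure on $M$ by
\[
m(A)=\int_A|\Rm_g|^pdv_g+\iint_{\mathcal D\cap(A\times\R)}|\Rm|^{p+1}dv\,dt+\ell_J^{-n}\vol_{g_J}(A\cap U_J).
\]
Adding \eqref{eq:mono0} and the inequalities \eqref{eq:mono} of all the steps, we see that the second term has mass at most $2\cE$. On $U_J$ we have $|R|\leq1/t$, so the third has mass at most $\cE$ by \eqref{eq:J}. Hence
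\begin{equation}\label{eq:mass}
m(M)\leq4\cE.
\end{equation}

\begin{lem}\label{lem:curv}
Let $j<J$ and $d_j(x)\geq5L$. If $\ell_j^2|\Rm|\geq\delta>0$ at some point of $B_j(x)\times[t_j,t_{j+1}]$, then
\[
m\big(B_{g_j}(x,2\ell_j)\big)\geq c(\delta)\,\ell_j^{-n}\vol_{g_j}B_j(x).
\]
\end{lem}
\begin{proof}
By \eqref{eq:shi} and the evolution equation, $\ell_j^2|\Rm|$ is uniformly Lipschitz in space and time at the scale $\ell_j$. So it is at least $\delta/2$ on the product of a ball of radius $c\delta\ell_j$ and a time interval of length $c\delta\ell_j^2$, and this product lies in $\mathcal D$. We conclude with the Bishop--Gromov inequality.
\end{proof}

The next lemma is the only place where the definition of the Yamabe invariant is used in the construction. Its constant does not depend on $c_0$.

\begin{lem}\label{lem:yamabe}
Let $B=B_j(x)$ be relatively compact in $U_j$, and let $v=\ell_j^{-n}\vol_{g_j}B$. If $m(B)\leq v$, then $\Y_+^p\leq C_1v$.
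\end{lem}
\begin{proof}
We rescale the flow so that $t_j=1$, and write $dv_t$ for the volume element of $g(t)$. Note that $B\times[0,1]\subset\mathcal D$. For $y\in B$, let
\[
E(y,t)=\int_t^1|\Rm|(y,t')\,dt'\leq\ve\log(1/t).
\]
Let $u\colon M\to[0,1]$ be supported in $\overline B$, equal to $1$ on the concentric ball $B'$ of radius $\frac12$, and $2$-Lipschitz for $g(1)$. There is $b=b(n)$ such that $dv_t$ and $|du|^2_{g(t)}dv_t$ lie between $e^{-bE}$ and $e^{bE}$ times their values at $t=1$. We may assume that $\ve$ was chosen with $3b\ve\leq\frac12$. By the H\"older inequality,
\begin{align*}
I:=\int_Be^{bE(y,0)}dv_1&=v+b\int_0^1\!\!\int_B|\Rm|\,e^{bE}dv_1dt\\
&\leq v+b\left(\int_0^1\!\!\int_B|\Rm|^{p+1}e^{-bE}dv_1dt\right)^{\frac1{p+1}}\left(\int_0^1\!\!\int_Be^{3bE}dv_1dt\right)^{\frac p{p+1}}\\
&\leq v+b\,m(B)^{\frac1{p+1}}(2v)^{\frac p{p+1}}\leq Cv.
\end{align*}
For the initial metric $g$, this gives $\int|du|^2dv_g\leq4I\leq Cv$ and $\vol_gB\leq I\leq Cv$. Consequently
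\[
\int R_gu^2dv_g\leq C\,m(B)^{\frac1p}(\vol_gB)^{1-\frac1p}\leq Cv.
\]
By the Cauchy--Schwarz and Bishop--Gromov inequalities,
\[
\int u^{\frac{2n}{n-2}}dv_g\geq\int_{B'}e^{-bE(y,0)}dv_1\geq\frac{(\vol_{g(1)}B')^2}I\geq cv.
\]
The Yamabe quotient of $u$ is therefore at most $Cv^{2/n}$.
\end{proof}

We choose $c_0<1/C_1$. Then $m(B_j(x))>\ell_j^{-n}\vol_{g_j}B_j(x)$ whenever (b) holds. Case (a) is covered by Lemma~\ref{lem:curv}, and the case $j=J$ by the definition of $m$. Thus
\begin{equation}\label{eq:seed}
m\big(B_{g_j}(x,2\ell_j)\big)\geq c\,\ell_j^{-n}\vol_{g_j}B_j(x)\qquad\text{for all }x\in S_j.
\end{equation}

\subsection{Proof of Proposition~\ref{prop:reg}}

On $Z_j$, we define
\[
\bar g=\chi_jg_j+(1-\chi_j)g_{j-1},\qquad r=\chi_j\ell_j+(1-\chi_j)\ell_{j-1}.
\]
These are smooth on $M$, because $\chi_j$ vanishes near $\partial U_j$ and equals $1$ near $\overline{U_{j+1}}$. On $U_j$ we have
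\begin{equation}\label{eq:diff}
g_j-g_{j-1}=-2\int_{t_{j-1}}^{t_j}\Ric\,dt.
\end{equation}
Together with \eqref{eq:chi} and \eqref{eq:shi}, this proves i).

The metrics $\hat g$ and $\ell_j^{-2}g_j$ are uniformly equivalent on $U_j\setminus U_{j+3}$. A path from $U_{j+3}$ to $\partial U_{j+2}$ has $g_{j+2}$-length at least $20L\ell_j$, hence $g_j$-length at least $10L\ell_j$ by \eqref{eq:ind}. We deduce:
\begin{itemize}
\item[$(*)$] if $x\in U_j\setminus U_{j+2}$, then $\hat g$ and $\ell_j^{-2}g_j$ are uniformly equivalent along every path in $U_j$ which starts at $x$ and has $g_j$-length at most $5L\ell_j$.
\end{itemize}
In particular, for such a point with $d_j(x)\geq5L$, the volume of $B_{\hat g}(x,1)$ is comparable to $\ell_j^{-n}\vol_{g_j}B_j(x)$, and $B_{g_j}(x,2\ell_j)\subset B_{\hat g}(x,C)$.

Let $x\in Z_j$. Since $d_{j-1}(x)>5L$ and $x\notin S_{j-1}$, condition (b) fails at $x$ at step $j-1$. With $(*)$, this proves iv).

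If $x\in Z_j\setminus S_j$, then $d_j(x)\leq5L$. By $(*)$, $x$ is at $\bar g$-distance at most $C\ell_j$ from a point of $\partial U_j\subset Z_{j-1}$. We repeat this argument until we reach a point $y\in S_i$ with $i\leq j$, which must happen because $\partial U_1=\emptyset$. Then $d_{\bar g}(x,y)\leq C\sum_{i\leq j}\ell_i\leq Cr(x)$ and $r(y)\leq\ell_j\leq2r(x)$. This proves ii).

Finally, suppose that $x\in Z_j$ and $r^2|\Rm_{\bar g}|(x)\geq\tau$. Let $\delta$ be the supremum of $\ell_{j-1}^2|\Rm|$ on $B_{j-1}(x)\times[t_{j-1},t_j]$. By \eqref{eq:diff}, \eqref{eq:shi} and interpolation, $\tau\leq C\sqrt\delta$. Lemma~\ref{lem:curv} and $(*)$ give
\[
\vol_{\hat g}B_{\hat g}(x,1)\leq C(\tau)\,m\big(B_{\hat g}(x,C)\big).
\]
By \eqref{eq:seed}, the same inequality holds for $x\in S$. So iii) follows from Lemma~\ref{lem:cover} and \eqref{eq:mass}. \qed

\section{The conformal change}\label{sec:conf}

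The curvature of $\hat g$ is bounded, but its volume is not bounded by $C\cE$. For instance, a flat annulus on which $r$ is comparable to the distance to the center becomes a long tube. To show that nothing else can go wrong, we replace $r$ by a comparable function which solves an elliptic equation.

\subsection{The equation}

Let $\psi\colon M\to[0,1]$ be a function with bounded $\hat g$-derivatives of all orders, equal to $1$ on the $1$-neighborhood of $S$ for $\hat g$ and supported in its $5$-neighborhood. For positive constants $\beta$ and $\kappa$, let $F=\kappa r^{-2}\psi$ and $N=\beta+n-2$. We consider on $(M,\bar g)$ the equation
\begin{equation}\label{eq:s}
\Delta s=N|ds|^2-\beta e^{-2s}+F.
\end{equation}

\begin{lem}\label{lem:s}
For suitable $\beta$ and $\kappa$ depending only on $n$, equation \eqref{eq:s} has a smooth solution with $cr\leq e^s\leq Cr$. The $\hat g$-derivatives of $s$ of all positive orders are bounded.
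\end{lem}
\begin{proof}
For $u=e^{-Ns}$, the equation is $\Delta u=N\beta u^{1+2/N}-NFu$. As $F\geq0$ is not identically zero, the first eigenvalue of $-\Delta-NF$ is negative. A small multiple of its positive eigenfunction is a subsolution, and a large constant is a supersolution. So there is a smooth positive solution.

For the upper bound, let
\[
D(x)^2=\min_{y\in S}\left(d_{\bar g}(x,y)^2+r(y)^2\right).
\]
By Proposition~\ref{prop:reg}~i) and~ii), $cr\leq D\leq Cr$. Let $x$ be a maximum point of $s-\log D$, let $y$ realize $D(x)$, and put $d=d_{\bar g}(x,y)\leq Cr(x)$.

Take a point $z$ on a minimizing geodesic from $x$ to $y$, at distance $\min(d,c\,r(x))$ from $x$. The curvature is at most $Cr(x)^{-2}$ along the segment from $z$ to $x$, which has no conjugate points. Using the branch of $\exp_z^{-1}$ given by this segment, set $f=(d_{\bar g}(y,z)+|\exp_z^{-1}(\cdot)|)^2$. This function is smooth near $x$, and $f\geq d_{\bar g}(y,\cdot)^2$ with equality at $x$. At $x$ we have $|df|=2d$, and $\Delta f\leq C_2$ by Laplacian comparison, where $C_2$ does not depend on $\beta$ or $\kappa$.

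The function $s-\frac12\log(f+r(y)^2)$ has a local maximum at $x$. At this point, $|ds|=d/D^2$ and $\Delta s\leq C_2/D^2$, so
\[
\beta e^{-2s}D^2\geq N\frac{d^2}{D^2}+FD^2-C_2.
\]
If $\psi(x)=1$, then $FD^2\geq c\kappa$. Otherwise $d_{\hat g}(x,y)\geq1$, so that $d\geq cD$. We fix $\beta$ and $\kappa$ so large that the right-hand side is at least $1$ in both cases. Then $e^s\leq\sqrt\beta D$ at $x$, and hence everywhere.

At a minimum point of $s-\log r$, we have $|ds|\leq C/r$ and $\Delta s\geq-C/r^2$. So \eqref{eq:s} gives $\beta e^{-2s}\leq C/r^2$ there, which is the lower bound.

The function $r^Nu$ now lies between two positive constants. It solves a semilinear elliptic equation whose coefficients are bounded for $\hat g$, with all their derivatives. The last assertion follows from the interior estimates.
\end{proof}

\subsection{The gradient estimate}

Let $\tilde g=e^{-2s}\bar g$. This metric is regular and uniformly equivalent to $\hat g$, and the $\tilde g$-derivatives of $s$ of all positive orders are bounded. Unless otherwise stated, norms, distances and volumes now refer to $\tilde g$. With $P=|ds|^2$, equation \eqref{eq:s} becomes
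\begin{equation}\label{eq:div}
\Delta s=\beta(P-1)+e^{2s}F.
\end{equation}
Since $\bar g=e^{2s}\tilde g$, we have
\[
\Ric_{\tilde g}=\Ric_{\bar g}+(n-2)(\nabla^2s-ds\otimes ds)+\big(\Delta s+(n-2)P\big)\tilde g.
\]
Outside the support of $F$, the Bochner formula therefore reads
\[
\tfrac12\Delta P=|\nabla^2s|^2+\beta P(P-1)+\Big(\beta+\frac{n-2}2\Big)\langle ds,dP\rangle+\Ric_{\bar g}(\nabla s,\nabla s).
\]
For $\tau\in(0,1)$, let $H_\tau=\supp F\cup\{r^2|\Rm_{\bar g}|\geq\tau\}$. Outside $H_\tau$, we obtain
\begin{equation}\label{eq:bochner}
|\nabla^2s|^2+\beta P(P-1)\leq\tfrac12\Delta P+C|dP|+C\tau.
\end{equation}
Let $C_3$ be an upper bound for $P$, and let $K_\tau$ be the closed $(C_3+3)/\tau$-neighborhood of $H_\tau$. By Proposition~\ref{prop:reg}~iii),
\begin{equation}\label{eq:K}
\vol N_{30}(K_\tau)\leq C(\tau)\,\cE.
\end{equation}

\begin{lem}\label{lem:grad}
Outside $K_\tau$, we have $P\leq1+C_4\tau$.
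\end{lem}
\begin{proof}
Let $x\notin K_\tau$, let $f_*$ be the mollified distance to $x$, and let $z$ be a maximum point of $P-\tau f_*$. Then $\tau f_*(z)\leq C_3+\tau f_*(x)$, so $d(x,z)\leq C_3/\tau+2$ and $z\notin H_\tau$. At $z$ we have $|dP|\leq C\tau$ and $\Delta P\leq C\tau$. By \eqref{eq:bochner}, $P(z)\leq1+C\tau$. Finally, $P(x)\leq P(z)+2\tau$.
\end{proof}

\section{The necks}\label{sec:necks}

By \eqref{eq:div} and Lemma~\ref{lem:grad}, $-\Delta s$ is almost nonnegative outside $K_\tau$, while its integral over $M$ vanishes. So $P$ should be close to $1$ on most of $M$. We first describe the region where this happens.

\subsection{The equality case in the gradient estimate}

For $\eta\geq\tau$, we say that $x$ is \emph{$\eta$-cylindrical} if the closed ball $\overline B(x,10)$ does not meet $K_\tau$ and $|P-1|<\eta$ on this ball. This is an open condition. We denote by $\Sigma_x$ the connected component of $x$ in its level set of $s$.

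\begin{lem}\label{lem:leaf}
There is $\eta_0(n)\in(0,\frac12)$ with the following property. If $x$ is $\eta$-cylindrical and $\tau\leq\eta\leq\eta_0$, then $\Sigma_x$ is a closed hypersurface of diameter at most $4$, to which Lemma~\ref{lem:round} applies. With $A=\vol(\bS^{n-1})/|\pi_1(\Sigma_x)|$, its area lies in $[A/2,2A]$ and
\begin{equation}\label{eq:flux}
\left|\int_{\Sigma_x}|ds|-A\right|\leq C\eta^{\frac14}A.
\end{equation}
\end{lem}
\begin{proof}
By interpolation, $|dP|+|\nabla^2P|\leq C\sqrt\eta$ on $B(x,9)$. So \eqref{eq:bochner} gives $|\nabla^2s|\leq C\eta^{1/4}$ there. If $e_1,e_2$ are or\-tho\-nor\-mal and orthogonal to $\nabla s$, then
\[
\sec_{\tilde g}(e_1,e_2)=e^{2s}\sec_{\bar g}(e_1,e_2)+\nabla^2s(e_1,e_1)+\nabla^2s(e_2,e_2)+P=1+O(\eta^{\frac14}).
\]
The second fundamental form of the level set is $O(\eta^{1/4})$, with bounded derivatives. Inside $B(x,9)$, the level set is thus regular and has sectional curvature $1+O(\eta^{1/4})$. Its geodesics starting at $x$ stay in this ball up to length $8$, and by the Bonnet--Myers argument they do not minimize beyond length $4$. Hence $\Sigma_x$ is closed and lies in the ball, and its diameter is at most $4$. The remaining assertions follow from Lemma~\ref{lem:round}~i).
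\end{proof}

Let $T\geq100$ be a large number, to be chosen later, and let $\tau=T^{-2}$. We assume that $(1+C_4)\tau<\eta_0$. Until $T$ is fixed, the constants $c$ and $C$ do not depend on it.

We call \emph{leaves} the hypersurfaces $\Sigma_x$ through the $\eta_0$-cylindrical points, and we let $\cN$ be their union. It does not meet $K_\tau$, and $\frac12\leq P\leq2$ on it. Near each leaf, the flow of $\nabla s/P$ maps leaves to leaves. So $\cN$ is open, and the space of leaves is a one-dimensional manifold on which $s$ is a local coordinate. This flow therefore identifies each connected component of $\cN$ with a product $\Sigma\times(a,b)$, in which $s$ is the second coordinate. We call these components \emph{necks}. The number $A$ is constant on a neck, and a point of the neck satisfies
\begin{equation}\label{eq:depth}
\tfrac12\min(s-a,b-s)\leq d(\cdot,M\setminus\cN)\leq2\min(s-a,b-s).
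\end{equation}
We say that a neck is \emph{long} if $b-a\geq5T$. There are finitely many long necks, since each of them contains a unit ball.

Let $q=1+C_4\tau-P$ outside $K_\tau$, and $q=0$ on $K_\tau$. By Lemma~\ref{lem:grad}, $\mu=q\,dv$ is a nonnegative measure.

\begin{lem}\label{lem:cut}
If $T$ is large, each long neck contains leaves $\Sigma^-=\{s=s^-\}$ and $\Sigma^+=\{s=s^+\}$, with $s^-\in[a+T,a+2T]$ and $s^+\in[b-2T,b-T]$, such that
\[
\left|\int_{\Sigma^+}|ds|-\int_{\Sigma^-}|ds|\right|\leq C\,T^{-\frac1{4n+4}}A.
\]
\end{lem}
\begin{proof}
On the neck, $q=C_4\tau-\Delta s/\beta$. By the divergence theorem,
\[
\mu(\Sigma\times[a+T,a+2T])\leq C(\tau T+1)A\leq CA.
\]
So there is an interval $I\subset[a+T,a+2T]$ of length $50$ with $\mu(\Sigma\times I)\leq CA/T$. Let $s^-$ be its midpoint and let $x\in\Sigma^-$. Then $B(x,11)\subset\Sigma\times I$.

Let $y\in\overline B(x,10)$ and $\delta=q(y)$. The ball $B(y,6)$ contains the slab $\{|s-s(y)|\leq\frac12\}$ of the neck, so its volume is at least $cA$. Since $q\geq\delta/2$ on $B(y,c\delta)$, the Bishop--Gromov inequality gives $c\delta^{n+1}A\leq CA/T$. Hence $x$ is $\eta$-cylindrical with $\eta=CT^{-1/(n+1)}$. We choose $s^+$ in the same way, and we apply \eqref{eq:flux} to both leaves.
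\end{proof}

\subsection{The volume estimate}

Let $M'$ be obtained from $M$ by removing $\Sigma\times(s^-,s^+)$ from each long neck.

\begin{prop}\label{prop:vol}
For a suitable $T=T(n)$, we have
\[
\vol M'+\sum_{\text{long necks}}A\leq C\,\cE.
\]
\end{prop}
\begin{proof}
Let $G=N_{12}(M\setminus\cN)$. By \eqref{eq:depth}, $G\subset M'$, and a neck with $b-a\leq1$ is contained in $G$. Any other neck meets $G$ in a set of volume at least $cA$, and meets $M'$ in a set of volume at most $CTA$. Therefore
\begin{equation}\label{eq:G}
\vol M'\leq CT\vol G,\qquad\sum_{\text{long necks}}A\leq C\vol G.
\end{equation}

Let $x\notin\cN$ be at distance at least $11$ from $K_\tau$. As $x$ is not $\eta_0$-cylindrical, there is $y\in\overline B(x,10)$ with $|P(y)-1|\geq\eta_0$. By Lemma~\ref{lem:grad}, this means that $P(y)\leq1-\eta_0$. Then $q\geq\eta_0/2$ on $B(y,c)$, and $\vol B(x,1)\leq C\mu(B(x,11))$. Lemma~\ref{lem:cover} and \eqref{eq:K} give
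\begin{equation}\label{eq:Gmu}
\vol G\leq C\mu(G)+C(\tau)\,\cE.
\end{equation}

On the other hand, $q=C_4\tau-\Delta s/\beta$ outside $K_\tau$, and $|\Delta s|\leq C$ everywhere. So
\[
\mu(G)\leq\mu(M')\leq C_4\tau\vol M'+\frac1\beta\left|\int_{M'}\Delta s\right|+C\vol K_\tau.
\]
By the divergence theorem, $\int_{M'}\Delta s$ is the sum over the long necks of the differences $\int_{\Sigma^-}|ds|-\int_{\Sigma^+}|ds|$. Using Lemma~\ref{lem:cut}, \eqref{eq:K}, \eqref{eq:G} and \eqref{eq:Gmu}, we get
\[
\vol G\leq C\left(T^{-1}+T^{-\frac1{4n+4}}\right)\vol G+C(\tau)\,\cE.
\]
We fix $T$ so large that the first term can be absorbed, and we conclude with \eqref{eq:G}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

We keep $\tilde g$ on $M'$ and change it on each of the pieces $\Sigma\times[s^-,s^+]$. On such a piece, $\tilde g=P^{-1}ds^2+\gamma_s$, and $s^+-s^-\geq T$. Let $\bar\gamma_s$ and $\phi_s$ be given by Lemma~\ref{lem:round}, so that $\phi_{s^-}=\mathrm{id}$ and $\bar\gamma_s=\phi_s^*\bar\gamma_{s^-}$.

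The vector field $\nabla s/P$ has bounded derivatives of all orders. On $\Sigma\times[s^-,s^-+1]$, the metric $\tilde g$ is therefore uniformly equivalent to $ds^2+\bar\gamma_{s^-}$, and it is bounded in $C^2$ with respect to this product. With a cut-off function of $s$, we interpolate on this slab from $\tilde g$ to $ds^2+\bar\gamma_{s^-}$. In the same way, we interpolate from $ds^2+\bar\gamma_{s^+}$ to $\tilde g$ on $\Sigma\times[s^+-1,s^+]$. The curvature of the resulting metrics is bounded by $C$.

On the remaining interval $I=[s^-+1,s^+-1]$, choose a smooth map $\alpha\colon I\to[s^-,s^+]$, equal to $s^-$ near the left end and to $s^+$ near the right end. Choose also a diffeomorphism $\omega\colon I\to[0,1]$ whose derivative is $1$ near both ends. We give $\Sigma\times I$ the pull-back of the product metric $\bar\gamma_{s^-}+d\omega^2$ on $\Sigma\times[0,1]$ by the diffeomorphism
\[
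(x,s)\mapsto(\phi_{\alpha(s)}(x),\omega(s)).
\]
This metric equals $ds^2+\bar\gamma_{s^-}$ near the left end and $ds^2+\bar\gamma_{s^+}$ near the right end.

We obtain a smooth metric $h$ on the same manifold $M$, with $|\sec_h|\leq C$. Each modified piece has diameter at most $C$ and volume at most $CA$. By Proposition~\ref{prop:vol}, $\vol(M,h)\leq C\cE$.

Every point is at $h$-distance at most $C$ from a unit ball of $\tilde g$ contained in $M'$. Such a ball has volume at least $c\Y_+^p$, by Proposition~\ref{prop:reg}~iv). By the Bishop--Gromov inequality, the same bound holds for all the unit balls of $h$, with another constant. It remains to multiply $h$ by a constant depending only on $n$. \qed

\section{Collapsing and finiteness}\label{sec:appl}

\subsection{Proof of Theorem~\ref{thm:minvol}}

We may assume that $M$ is connected. A metric with $|\sec|\leq1$ satisfies $\cE\leq C\vol$, which gives the first inequality. The second one follows from Theorem~\ref{thm:main}, unless $M$ has a flat metric, in which case both sides vanish.

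If $\cE(g)$ is small, then $M$ has a metric with $|\sec|\leq1$ and small volume. Its injectivity radius is small at every point, so $M$ has an $F$-structure of positive rank by the theorem of J.~Cheeger and M.~Gromov \cite{CG}. X.~Rong proved in \cite{Rong} that a closed four-manifold with $|\sec|\leq1$ and sufficiently small volume has zero minimal volume. This gives the last assertion. \qed

\subsection{Proof of Theorem~\ref{thm:finite}}

Let $h$ be given by Theorem~\ref{thm:main}. A family of disjoint unit balls of $h$ has at most $C\cE(g)/\Y(M,[g])^{n/2}\leq C\Lambda^{n/2}$ elements. As $M$ is connected, this bounds the diameter. By M.~Gromov's theorem \cite{Gro81}, the Betti numbers over any field are bounded in terms of the dimension, the diameter and a lower bound on the sectional curvature. This proves i).

A.~Petrunin and W.~Tuschmann \cite{PT} showed that, for given $n$ and $D$, there are finitely many diffeomorphism types of closed simply connected $n$-manifolds with finite $\pi_2$, $|\sec|\leq1$ and diameter at most $D$. This proves ii).

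If $\Y(M,[g])\geq Y_0$, the volume of $h$ is also bounded from below, and Cheeger's finiteness theorem \cite{Che,Pet} applies. Moreover, by \cite{CGT}, the injectivity radius of $h$ is at least some $i_0(n,Y_0)\in(0,1)$. The balls of radius $i_0/4$ around the points of a maximal $i_0/4$-separated set are convex and cover $M$. There are at most $C(n,Y_0)\cE(g)$ of them, and each meets at most $C(n)$ others. The nerve of this cover is the required complex. \qed

\subsection{Dimension four}

To prove Theorem~\ref{thm:four}, let $g$ be a Yamabe minimizer in the given conformal class, and put $\Y=\Y(M,[g])$. Then $\int_MR_g^2dv_g=\Y^2\leq\Y(\bS^4)^2=384\pi^2$, and the Gauss--Bonnet formula reads
\begin{equation}\label{eq:GB}
8\pi^2\chi(M)=\int_M|W_g|^2dv_g-\frac12\int_M|\mathring{\Ric}_g|^2dv_g+\frac{\Y^2}{24}.
\end{equation}
It follows that $\cE(g)\leq C(1+\Lambda)$, and Theorem~\ref{thm:finite}~iii) applies.

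Under the hypotheses of Corollary~\ref{cor:four}, formula \eqref{eq:GB} gives $\Y^2\geq192\pi^2\delta\,\chi(M)$. Hence $\Y^2\geq192\pi^2\delta$ and $1\leq\chi(M)\leq2/\delta$, so that $\int_M|W_g|^2dv_g\leq16\pi^2/\delta$. The corollary follows from Theorem~\ref{thm:four}. \qed

\end{document}
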